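\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\ff}{\mathbb F}
\newcommand{\pp}{\mathbb P}
\newcommand{\aaa}{\mathbb A}
\newcommand{\laz}{\mathbb L}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Sch}{\mathbf{Sch}}
\newcommand{\Sm}{\mathbf{Sm}}
\newcommand{\Proj}{\mathbf{Proj}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\MO}{M^{\Omega}}
\newcommand{\un}[1]{\underline{#1}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\LA}{L_{\aaa^1}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Op}{Op}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
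\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Unstable Operations in Algebraic Cobordism\\ of Singular Schemes over an Arbitrary Base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Vishik proved that, for smooth varieties over a field of characteristic zero, an operation from a free theory is the same thing as its action on products of projective spaces. We prove this for the category of all schemes of finite presentation over an arbitrary base. The schemes may be singular and of mixed characteristic, and no prime is inverted. The operation need not be additive, and the target is any theory which factors through cobordism motives. As applications, we extend all operations between free theories to arbitrary schemes, classify the multiplicative ones, and show that the algebraic cobordism of any scheme is generated over the Lazard ring in non-negative degrees. Resolution of singularities is used only over $\qq$.
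\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{free theory} is one obtained from algebraic cobordism by a change of coefficients. The main theorem of Vishik's paper \cite{SU} identifies additive operations from such a theory with compatible families of maps on products of projective spaces. Vishik later removed the additivity assumption \cite{PO}. The topological prototype is due to Kashiwabara \cite{Ka}. Vishik's proofs go by induction on dimension. They use resolution of singularities, weak factorization and a localization sequence for the target, and they apply to smooth varieties over a field of characteristic zero.

Particular theories have been treated in other settings. Riou \cite{Ri} described operations in $K$-theory over a regular base. Steenrod operations at the characteristic were constructed by Primozic \cite{Pr} and Annala--Elmanto \cite{AE}. Bachmann and Hopkins \cite{BH} have now determined the motivic Eilenberg--Mac Lane spaces at the characteristic, and deduced the Hopkins--Morel isomorphism over any base.

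In this article we remove both the field and the smoothness assumption. For any scheme $X$ put $\Omega^*(X)=\MGL^{2*,*}(X)$. For a graded module $A$ over the Lazard ring $\laz$ put $A^*(X)=\Omega^*(X)\otimes_{\laz}A$. Schemes are always quasi-compact and separated, and $\Sch_S$ is the category of finitely presented $S$-schemes. The main result, proved in Section \ref{sec:main}, is the following.

\begin{theorem}\label{MAIN}
Let $S$ be any scheme, $A$ any graded $\laz$-module, $n\in\zz$, and $B$ any target theory on $\Sch_S$ in the sense of Definition \ref{target}. Then restriction is a bijection from the set of operations $A^n\to B$ on $\Sch_S$ to the set of families of maps
$$
A[[z_1,\dots,z_l]]^n\longrightarrow B\big((\pp^\infty_S)^{\times l}\big),\qquad l\ge0,
$$
which commute with pull-backs along permutations of factors, partial diagonals, partial Segre embeddings, partial point embeddings and partial projections. An operation is additive if and only if its family is.
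\end{theorem}

Here $A[[z_1,\dots,z_l]]^n=A^n((\pp^\infty_\zz)^{\times l})$ is the group of power series of degree $n$. Among the targets are all free theories, and the groups $E^{a,b}$ in every bidegree for every oriented motivic spectrum $E$. The hypothesis that the source is free cannot be dropped (Remark \ref{converse}).

On smooth schemes we get the existence part of Vishik's theorem over any base, with no localization axiom (Corollary \ref{smooth}). We also get the following two results.

\begin{theorem}\label{MULT}
Let $A$ be a graded $\laz$-algebra. Let $B^*$ be the free theory of a graded $\laz$-algebra, or the theory $E^{2*,*}$ of an oriented commutative ring spectrum over $S$. Then multiplicative operations $A^*\to B^*$ on $\Sch_S$ correspond bijectively to morphisms of formal group laws $(A,F_A)\to(B^*(S),F_B)$.
\end{theorem}

\begin{theorem}\label{GEN}
For every scheme $X$, the $\laz$-module $\Omega^*(X)$ is generated by idempotents and by elements of positive degree.
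\end{theorem}

Theorem \ref{GEN} is due to Quillen \cite{Qu} for finite complexes, and to Levine--Morel \cite{LM} for smooth varieties in characteristic zero.

Induction on dimension is not available for singular schemes, so we proceed differently. Let $\cZ_n$ be the presheaf of spaces on $\Sch_\zz$ which represents $\Omega^n$. We write its cobordism motive as a filtered colimit in two ways. First, it is a sum of Tate motives, all coming from products of projective spaces (Theorem \ref{TATE}). Second, it is the colimit of the motives of a sequence of singular affine schemes, through which every class on an affine scheme factors by an actual morphism (Proposition \ref{cells}). The first presentation computes families, and the second computes operations.

The statement that the corresponding spaces on smooth varieties over a field have Tate motives is Hopkins' Wilson space hypothesis \cite[Conjecture 1.6]{BEH}. We prove the case we need in Section \ref{sec:spaces}. It serves here as a tool, and we claim no priority for it. Its proof combines \cite{BH}, \cite{HKO} and \cite{Vo} with the Hilbert scheme models of \cite{EHK}, Vishik's splitting principle \cite{IM}, and a specialization argument of the kind used by Frankland--Spitzweck \cite{FS} and Primozic. The passage to singular schemes rests on the work of Bachmann--Elmanto--Morrow \cite{BEM}. Singular schemes were used to approximate motivic spaces by Annala--Shin \cite{AS}. The papers \cite{BH} and \cite{BEM} are preprints at present; what we use from them is stated in Section \ref{sec:tools}.

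One question is left open. The uniqueness in Theorem \ref{MAIN} concerns operations defined on all of $\Sch_S$. We do not prove that an operation defined only on smooth $S$-schemes is determined by its family. Over a field of characteristic zero this is shown in \cite{SU} and \cite{PO}.

\section{Algebraic cobordism of schemes}

\subsection{Main definitions}

We write $\Sch$ and $\Sm$ for the categories of finite type and of smooth schemes over $\zz$. We abbreviate $\Sigma^{2q,q}N$ to $N\{q\}$, and $\Sigma^{2q,q}H\zz$ to $\zz\{q\}$. The effective covers and the slices are $f_q$ and $s_q$. A motivic spectrum is \emph{$c$-connective} if it is the $c$-fold suspension of a very effective one. The ring $\laz$ lives in non-positive degrees.

For $N\in\SH(\zz)$ and a scheme $X$, let $\un N(X)$ be the spectrum of maps $1_X\to N_X$ in $\SH(X)$. The presheaf $\un N$ is $\aaa^1$-invariant, satisfies cdh descent, and takes limits of schemes with affine transition maps to colimits. It also satisfies Milnor excision \cite{EHIK}. Its restriction to $\Sm$ is denoted $N^{\sm}$.

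Start with the $\aaa^1$-invariant presheaves of spaces on $\Sch_S$ which satisfy cdh excision, invert $\pp^1$, and pass to $\MGL$-modules. We call the result $\cD(S)$. There is a functor $\MO$ from presheaves of spaces on $\Sch_S$ to $\cD(S)$. It preserves colimits, takes products to tensor products, and takes schemes to compact objects.

\begin{definition}\label{target}
A \emph{target theory} on $\Sch_S$ is a presheaf $B=\tilde B\circ\MO$, where $\tilde B$ is an additive contravariant functor from the homotopy category of compact objects of $\cD(S)$ to abelian groups. An \emph{operation} $A^n\to B$ is a morphism of presheaves of sets. The set of operations is denoted $\Op(A^n,B)$.
\end{definition}

No exactness is required of $\tilde B$.

\begin{example}
(1) Let $E$ be an $\MGL$-module in the homotopy category of $\SH(S)$, for instance an oriented ring spectrum. Then $E^{a,b}$ is a target theory: take for $\tilde B(C)$ the group of module maps $C\to\Sigma^{a,b}E$. This gives the usual $E$-cohomology of singular schemes by \cite{Kh}.

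(2) Each graded piece of a free theory is a target theory. Take that piece of $\big(\bigoplus_q[C,\MGL\{q\}]\big)\otimes_\laz A$.
\end{example}

\subsection{The category $\Proj$}

Let $\Proj\subset\Sch$ be the full subcategory of finite products $P=\pp^{r_1}\times\dots\times\pp^{r_l}$. We have $\Omega^*(\Spec\zz)=\laz$ by Lemma \ref{conn}(3), so $A^*(P)=A[z_1,\dots,z_l]/(z_i^{r_i+1})$. The motive $\MO(P)$ is a finite sum of Tate motives. Hence $B(P_S)$ also consists of truncated polynomials, with coefficients in the graded $\laz$-module
$$
\mathsf B=\bigoplus_q\tilde B(\MGL\{q\}),
$$
whose $q$-th summand has degree $-q$. Values on $(\pp^\infty)^{\times l}$ are defined as inverse limits. The next lemma is the continuity of operations observed in \cite{PO}.

\begin{lemma}\label{cont}
The families of Theorem \ref{MAIN} are the same as natural transformations $A^n(P)\to B(P_S)$ on $\Proj$.
\end{lemma}

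\begin{proof}
A transformation gives a family by passing to the limit. Conversely, let $G$ be a family, and let $v=u+z_1^{r+1}f$. Introduce new variables $y_0,\dots,y_r$ and put $w=u+y_0\cdots y_rf$. The series $G(w)-G(u)$ vanishes when any $y_i$ is set to zero, so it is divisible by $y_0\cdots y_r$. Setting all $y_i=z_1$ gives $G(v)\equiv G(u)$ modulo $z_1^{r+1}$.

Thus $G$ descends to each $P\in\Proj$. The pull-back along a morphism of $\Proj$ depends only on the pull-backs of the bundles $O(1)_i$, and these have non-negative multidegrees. It is therefore a truncation of a composite of the five kinds of pull-backs listed, and $G$ commutes with it.
\end{proof}

\section{Operations on products of projective spaces}

Let $\Omega_*(P)$ be the free $\laz$-module dual to $\Omega^*(P)$. For a presheaf of sets $F$ on $\Proj$, put
$$
\cH(F)=\colim_{P,\ u\in F(P)}\Omega_*(P).
$$
The functor $\cH$ preserves colimits. By the K\"unneth formula it takes finite products to tensor products. Since $B(P_S)=\Hom_\laz(\Omega_*(P),\mathsf B)$, we have
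\begin{equation}\label{corep}
\{\text{transformations }F\to B\text{ on }\Proj\}=\Hom_\laz(\cH(F),\mathsf B).
\end{equation}
We write $\cH(A)$ for $\cH(A^0(-))$. Let $\laz\langle n\rangle$ be the free module on a generator of degree $-n$, so that $\laz\langle n\rangle^0(-)=\Omega^n$. Let $\un{MU}_{2n}$ be the $2n$-th space of the $\Omega$-spectrum $MU$. An element of $\Omega^n(P)$ is a homotopy class $P(\mathbb C)\to\un{MU}_{2n}$. The following is a form of Kashiwabara's theorem.

\begin{proposition}\label{RW}
The resulting map $\cH(\laz\langle n\rangle)\to MU_*(\un{MU}_{2n})$ is an isomorphism. In particular, $\cH(A)$ is free for every free module $A$ of finite rank.
\end{proposition}

\begin{proof}
We use the theorem of Ravenel--Wilson \cite[\S4]{RW}. The spaces $\un{MU}_{2n}$ have free homology, concentrated in even degrees. The Hopf ring $MU_*(\un{MU}_{2*})$ is freely generated over the ring-ring $\laz[\laz]$ by the classes $b_i$ coming from $\mathbb C\pp^\infty$, subject to the relation $b(s+_Ft)=b(s)+_{[F]}b(t)$.

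As $\Omega^*$ is a presheaf of graded rings, $\cH(\Omega^*)$ is a Hopf ring over $\laz[\laz]$. It contains classes $b_i$, coming from $z\in\Omega^1(\pp^r)$. These satisfy the relation, by naturality for the Segre embeddings. They generate, because each $u\in\Omega^*(P)$ is a polynomial in the $z_i$ over $\laz$. So we have a surjection $MU_*(\un{MU}_{2*})\to\cH(\Omega^*)$, whose composite with our map is the identity.
\end{proof}

Now let $n\le0$, and let $A_+\subset\laz\langle n\rangle$ be the submodule of elements of negative degree. Separating the constant term gives $\Omega^n(P)=\laz^n\times A_+^0(P)$. So $\cH(A_+)=MU_*(Y)$, where $Y$ is the base point component of $\un{MU}_{2n}$.

\begin{proposition}\label{resol}
Let $A_\bullet\to A_+$ be a simplicial resolution by free modules whose generators have negative degrees and are finite in number in each degree. Then $\cH(A_\bullet)\to\cH(A_+)$ is a resolution. Moreover, $A_0^0\to A_+^0$ has a section as a map of presheaves of sets on $\Proj$.
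\end{proposition}

\begin{proof}
Let $Y_j$ be the infinite loop space of the free $MU$-module with homotopy $A_j$. We get an augmented simplicial object $Y_\bullet\to Y$ in the pointed homotopy category, and $\cH(A_j)=MU_*(Y_j)$.

Let $W$ be any of these spaces. Then $MU\wedge W$ is a free $MU$-module on generators of positive dimension. So $[W,Y_\bullet]\to[W,Y]$ is obtained by applying $\Hom_\laz(\widetilde{MU}_*W,-)$ to $A_\bullet\to A_+$. It is therefore a trivial Kan fibration. Taking $W=Y$ gives the section.

Now linearize the homotopy category. The augmented complex $\zz[Y_\bullet]\to\zz[Y]$ becomes exact under $\Hom(\zz[W],-)$ for each of its terms $W$. Hence it is contractible, and it remains so after applying $MU_*$.
\end{proof}

\section{The spaces of algebraic cobordism}\label{sec:spaces}

Let $N$ be an $\MGL$-module over $\zz$, and let $A=A(N)$ be given by $A^{-q}=\pi_{2q,q}N$. Put $\cZ(N)=\Omega^\infty\un N$, a presheaf of spaces on $\Sch$. Let $Z(N)$ be its restriction to $\Sm$. For $N=\MGL\{n\}$ we write $\cZ_n$ and $Z_n$.

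Each $u\in A^0(P)$ defines a map $P\to Z(N)$. This gives a homomorphism $\cH(A)\to\MGL_{2*,*}(Z(N))$, natural in $N$. If $\cH(A)$ is free, let $\cT(A)$ be the sum of Tate motives $\MGL\{q\}$ on a basis of it. We obtain maps
$$
\cT(A)\to\MGL\wedge Z(N)_+\ \text{ in }\SH(\zz),\qquad \cT(A)\to\MO(\cZ(N))\ \text{ in }\cD(\zz).
$$
The motive of every $u$ as above factors through $\cT(A)$.

\begin{theorem}\label{TATE}
If $N$ is a finite sum of modules $\MGL\{n\}$, $n\in\zz$, then $\cT(A)\to\MO(\cZ(N))$ is an equivalence.
\end{theorem}

Both sides take sums to tensor products, so it is enough to treat $N=\MGL\{n\}$.

\subsection{From smooth to singular schemes}

Let $\lambda$ be left Kan extension from $\Sm$ to $\Sch$, followed by cdh sheafification. It preserves colimits and finite products. Hence it preserves the connectivity of sheaves of spectra. On connective sheaves, which are grouplike commutative monoids, it commutes with $\Omega^\infty$.

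\begin{proposition}\label{sing}
Let $N=f_1(\MGL\{n\})$; for $n\ge1$ this is $\MGL\{n\}$. Then the cdh sheaf $\un N$ is $1$-connective, and $\Sigma^\infty\lambda Z(N)\to\Sigma^\infty\cZ(N)$ becomes an equivalence of sheaves of spectra after applying $\LA$.
\end{proposition}

\begin{proof}
\emph{Step 1. The cdh sheaf $\un{\zz\{q\}}$ is $1$-connective for $q\ge1$.} For $q=1$ use Theorem \ref{BEM}(1). For $q\ge2$ we show that it is $(q-1)$-connective. This can be checked on henselian valuation rings $V$ \cite{GK}.

If $V$ contains a field, the value is $q$-connective by Theorem \ref{BEM}(2),(4). Otherwise $V$ has mixed characteristic $(0,p)$. Put $\mathfrak q=\sqrt{pV}$ and $\mathfrak p=\bigcap_ip^iV$. Then $W=(V/\mathfrak p)_{\mathfrak q}$ has rank one, and
$$
V=V_{\mathfrak p}\times_{\kappa(\mathfrak p)}W\times_{\kappa(\mathfrak q)}V/\mathfrak q .
$$
By Milnor excision, applied twice, our sheaf preserves this fibre product. Its value on $W$ is $(q-1)$-connective by Theorem \ref{BEM}(3). The other four rings are henselian valuation rings containing a field. So the value on $V$ is $(q-1)$-connective.

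\emph{Step 2. Connectivity of $\un N$.} Let $\gamma\in\pi_i\un N(X)$ with $i\le0$. By Step 1 and Theorem \ref{HM}, for any $r$ the class $\gamma$ lifts to $f_rN$ on some cdh covering of $X$. The covering can be refined to one of dimension at most $\dim X$. For $r>\dim X$ the lift is zero by Lemma \ref{conn}(2). So $\un N$ is $1$-connective. The same argument, with Theorem \ref{BEM}(4) in place of Step 1, shows that the Nisnevich sheaf $(f_rN)^{\sm}$ is $r$-connective.

\emph{Step 3. The map $\LA\lambda N^{\sm}\to\un N$ is an equivalence.} For $N/f_rN$ in place of $N$ this follows from Theorem \ref{BEM}(2). For $f_rN$, both sides have $(r-\dim X)$-connective sections over $X$, by Step 2 and Lemma \ref{conn}. Let $r$ tend to infinity.

\emph{Step 4.} Both $\lambda N^{\sm}$ and $\un N$ are $1$-connective, and their infinite loop spaces are $\lambda Z(N)$ and $\cZ(N)$. We use the tower $P_d$ of Theorem \ref{tower}. The $\LA$-equivalences are closed under smash products and colimits. So $P_d(\lambda N^{\sm})\to P_d(\un N)$ is an $\LA$-equivalence for every $d$. By Lemma \ref{conn}(1), the cofibre of the map in the statement has, after $\LA$, sections over $X$ which are $(d-\dim X)$-connective for every $d$. They vanish.
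\end{proof}

\subsection{Prime fields}

In this subsection $n\ge1$, and $k$ is a prime field. Let $Z_k$ be the infinite loop space of $\MGL\{n\}$ on smooth $k$-schemes. We write $M$ for the motive in $H\zz$-modules. Put
$$
\bar\cH=\cH(\laz\langle n\rangle)\otimes_\laz\zz=H_*(\un{MU}_{2n}),\qquad \bar\cT=\bigoplus_m\bar\cH_{2m}\otimes\zz\{m\}.
$$
We study the map $\theta_k:\bar\cT\to M(Z_k)$.

\begin{lemma}\label{three}
\begin{itemize}
\item[$(1)$] $\theta_k\otimes\qq$ is an equivalence.
\item[$(2)$] $s_mM(Z_k)=C_m\otimes\zz\{m\}$ for a complex $C_m$ of abelian groups.
\item[$(3)$] $f_mM(Z_k)$ is $m$-connective. In particular, $C_m$ is connective.
\end{itemize}
\end{lemma}

\begin{proof}
Write $N=\MGL\{n\}$.

(1) Choose a homogeneous $\zz$-basis of $\laz$. A basis element $x$ of degree $n-q$ gives a map $(\pp^1)^{\wedge q}\to Z_k$, corresponding to $xz_1\cdots z_q$. These classes identify $N\otimes\qq$ with $\bigoplus_x\qq\{q\}$. By Proposition \ref{EM}(1), the map $\bigoplus_x\Sigma^\infty(\pp^1)^{\wedge q}\to N^{\sm}$ is an equivalence on rational motives. By Theorem \ref{tower}, so is the induced map of infinite loop spaces. Thus $M(Z_k)\otimes\qq$ is the free commutative algebra on $\bigoplus_x\qq\{q\}$. The ring $\bar\cH\otimes\qq$ is polynomial on the same classes, and $\theta_k$ respects products of classes.

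(2) The map from $\tilde M(Z_k)$ to $M_d=M\big(P_d((N/f_dN)^{\sm})\big)$ has $d$-connective fibre. The motive $M_d$ is built from the motives $M(\zz\{q\}^{\sm})$ by extensions, tensor products and colimits. It is therefore cellular by Proposition \ref{EM}(2), and its slices have the required form. The functors $f_m$, and so the $s_m$, preserve connectivity \cite{Ba}. Since $d$ is arbitrary, (2) follows.

(3) It suffices to check this after localizing at each prime $\ell$. If $\ell=p$ is the characteristic, then $(M_d)_{(p)}\in\cC_p$ by Proposition \ref{EM}(3). So $f_m(M_d)_{(p)}$ is $m$-connective, and we let $d$ tend to infinity.

Let $\ell$ be invertible in $k$. The functor $f_m$ preserves filtered colimits. By Proposition \ref{hilb}, it is then enough to show that, for each smooth quasi-projective $X$ and $\alpha\in\Omega^n(X)$, the map $M(\alpha)_{(\ell)}$ factors through a motive with property (3).

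By Gabber's theorem \cite{IT} there is a projective generically finite map $X'\to X$ of degree prime to $\ell$, with $X'$ open in a smooth projective variety $\bar X'$. The Gysin map splits $M(X')_{(\ell)}\to M(X)_{(\ell)}$. By Theorem \ref{HM}, the groups $\MGL^{2*+1,*}$ vanish on smooth varieties. So, by purity and stratification of the boundary, $\alpha|_{X'}$ extends to $\bar X'$. Thus $M(\alpha)_{(\ell)}$ factors through $M(\bar X')_{(\ell)}$. Finally, $M(\bar X')$ has property (3) by duality, since $H^{a,b}(U\times\bar X')=0$ for smooth $U$ and $a>2b$.
\end{proof}

By (3), the cofibre of $\theta_k$ is zero as soon as all its slices are zero.

\begin{proposition}\label{overQ}
The map $\theta_\qq$ is an equivalence.
\end{proposition}

\begin{proof}
Let $X$ be smooth and quasi-projective over $\qq$, and $\alpha\in\Omega^n(X)$. Extend $\alpha$ to a smooth compactification $\bar X$. By \cite[Theorem 6.1]{IM}, every Chow class on a smooth projective variety becomes a polynomial in divisor classes on a smooth blow-up. We have $\Omega^*\otimes_\laz\zz=\mathrm{CH}^*$, and $\Omega^q$ vanishes above the dimension \cite{LM}, \cite{Le}. Descending induction on the degree gives a smooth blow-up $\tilde X\to\bar X$ on which $\alpha$ is an $\laz$-polynomial in first Chern classes.

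Every line bundle is a difference of very ample ones. So $\alpha|_{\tilde X}$ is pulled back from some $P\in\Proj$. Since $M(\tilde X)\to M(\bar X)$ splits, $M(\alpha)$ factors through $\theta_\qq$.

By Proposition \ref{hilb}, every map from a compact object to $M(Z_\qq)$ now factors through $\theta_\qq$. Hence $\bar\cH_{2m}\to H_*(C_m)$ is surjective. It is injective by Lemma \ref{three}(1), since $\bar\cH$ has no torsion.
\end{proof}

\begin{proposition}\label{overFp}
Let $k=\ff_p$, and $i:\Spec k\to\Spec\zz_{(p)}$. Then both maps
$$
\bar\cT\longrightarrow i^*M(Z_n)\longrightarrow M(Z_k)
$$
are equivalences.
\end{proposition}

\begin{proof}
\emph{The first map is split injective.} By Proposition \ref{overQ}, the cofibre of $\bar\cT\to M(Z_n)$ over $\zz_{(p)}$ is supported on the closed point. Its connecting map to $\bar\cT[1]$ therefore factors through $i_*i^!\bar\cT[1]$. By Theorem \ref{BEM}(5), $i^!\bar\cT\to i^*\bar\cT$ is a sum of maps $\zz\{m-1\}\to\zz\{m\}$. These are zero, as $\mathrm{CH}^1(\Spec k)=0$. So $i^*$ of the connecting map vanishes.

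\emph{The second map is split injective.} Any $E\in\SH(k)$ extends to an $\aaa^1$-invariant cdh sheaf on $\Sch_k$. Consider the restrictions
$$
E^{*,*}(\cZ_n|_{\Sch_k})\to E^{*,*}(Z_k)\to E^{*,*}(i^*Z_n).
$$
The composite is bijective by Proposition \ref{sing}. So the second arrow is surjective for every $E$. Taking $E=\Sigma^\infty(i^*Z_n)_+$ gives a retraction.

It remains to show that $\theta_k$ is an equivalence. We have $M(Z_k)=\bar\cT\oplus Q$. Suppose $Q\ne0$, and let $s_mQ=C\otimes\zz\{m\}$ be its first non-zero slice. By Lemma \ref{three}, $C$ is connective and has torsion homology. Hence $H_s(C/\ell)\ne0$ for some prime $\ell$ and some $s\ge1$. Choose a map $C/\ell\to\ff_\ell[s]$ which is non-zero on $H_s$. It defines a class
$$
c:\ M(Z_k)\to Q\to s_mQ\to\ff_\ell\{m\}[s],
$$
which acts non-trivially on $\pi_{2m+s,m}(s_m(-)/\ell)$. This functor commutes with filtered colimits. So $c$ is non-zero on some compact object, and, by Proposition \ref{hilb}, on some smooth variety $X$. But $H^{2m+s,m}(X,\ff_\ell)=0$.
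\end{proof}

\subsection{Proof of Theorem \ref{TATE}}

\emph{The case $n\ge1$.} Let $Q$ be the cofibre of $\cT(\laz\langle n\rangle)\to\MGL\wedge Z_{n+}$ in $\SH(\zz)$. Its pull-back $Q_k$ to a prime field is connective. By the last two propositions, $Q_k\otimes_{\MGL}H\zz=0$. So $Q_k=Q_k\otimes_{\MGL}f_1\MGL$. As $f_1\MGL$ is $1$-connective, $Q_k$ is infinitely connective, hence zero. Pull-backs to residue fields are jointly conservative \cite[Proposition B.3]{BHo}, so $Q=0$. Now pass to $\cD(\zz)$ and apply Proposition \ref{sing}.

By taking products and filtered colimits, we get the statement for arbitrary sums of modules $\MGL\{q\}$ with $q\ge1$.

\smallskip
\emph{The case $n\le0$.} Put $N=f_1(\MGL\{n\})$, so that $A(N)=A_+$. By Theorem \ref{BEM}(1), the sheaf $\cZ_n$ is the disjoint union of the translates of $\cZ(N)$ by the elements of $\laz^n$. The module $\cH(\laz\langle n\rangle)$ splits in the same way. So it suffices to treat $N$.

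Put $N^{(0)}=N$. Given $N^{(j)}$, choose a sum $F_j$ of modules $\MGL\{q\}$, $q\ge1$, with finitely many summands for each $q$, and a map $F_j\to N^{(j)}$ which is surjective on $\pi_{2*,*}$. Let $N^{(j+1)}$ be its fibre. By induction, Lemma \ref{conn}(3) applies to every $N^{(j)}$, and $A(N^{(j+1)})$ is the kernel of $A(F_j)\to A(N^{(j)})$.

The fibres of the maps $N\to N^{(j+1)}[j+1]$ form a filtered object with graded pieces $F_j[j]$. The Dold--Kan correspondence \cite[Theorem 1.2.4.1]{HA} turns it into an augmented simplicial module $N_\bullet\to N$, whose terms are finite sums of the $F_j$. Then $A_\bullet=A(N_\bullet)$ is a resolution as in Proposition \ref{resol}.

The map $|N_\bullet|\to N$ is an equivalence on slices. By Theorem \ref{HM} and Lemma \ref{conn}(2), it induces an equivalence of sheaves on $\Sch$. All these sheaves are connective by Proposition \ref{sing}, so $\cZ(N)=|\cZ(N_\bullet)|$.

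For compact $C\in\cD(\zz)$, the case already proved gives a spectral sequence converging to $[C,\MO(\cZ(N))]_{**}$, with first page $[C,\MGL]_{**}\otimes_\laz\cH(A_\bullet)$. By Proposition \ref{resol}, $\cH(A_\bullet)$ is a free resolution of the free module $\cH(A_+)$. So the spectral sequence collapses to $[C,\MGL]_{**}\otimes_\laz\cH(A_+)=[C,\cT(A_+)]_{**}$. \qed

\section{From products of projective spaces to $\Sch_S$}\label{sec:main}

An operation is only assumed to commute with morphisms of schemes. So we must express $\cZ(N)$ through schemes and their morphisms. This is where singular schemes are needed.

\begin{proposition}\label{cells}
Let $N$ be as in Theorem \ref{TATE}, and $\cZ=\cZ(N)$. There is a sequence $X_0\to X_1\to\cdots$ of affine schemes in $\Sch$, with compatible maps $\xi_i:X_i\to\cZ$, such that:
\begin{itemize}
\item[$(1)$] for affine $U\in\Sch$, every element of $\pi_0\cZ(U)$ is $f^*\xi_i$ for some morphism $f:U\to X_i$;
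\item[$(2)$] $\colim\MO(X_i)\to\MO(\cZ)$ is an equivalence.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\Delta^m$ be the algebraic simplex. A \emph{problem} for $(X_i,\xi_i)$ consists of an affine $U\in\Sch$, an integer $m\ge0$, a morphism $f:U\times\partial\Delta^m\to X_i$, and an extension $\eta$ of $f^*\xi_i$ to $U\times\Delta^m$. The extension is a point of a homotopy fibre, taken up to homotopy.

Given a problem, form the ring
$$
R=\mathcal O(X_i)\times_{\mathcal O(U\times\partial\Delta^m)}\mathcal O(U\times\Delta^m).
$$
By Milnor excision, $\xi_i$ and $\eta$ glue to a point of $\cZ(\Spec R)$. By continuity, this point comes from a finitely generated subring. Let $X_{i+1}$ be the spectrum of that subring, and $\xi_{i+1}$ the resulting map. Then $f$ extends to a morphism $U\times\Delta^m\to X_{i+1}$ which induces $\eta$. We say that the problem is solved.

The category $\Sch$ is essentially countable, and the homotopy groups of the spaces $\cZ(U)$ are countable \cite{NS}. So each stage has countably many problems. Starting with $X_0=\emptyset$, we can arrange that every problem is solved at some later stage.

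Let $X_\infty$ be the colimit presheaf. The scheme $U\times\partial\Delta^m$ is the colimit of its faces, both among affine schemes and among cdh sheaves. So our construction says that
$$
X_\infty(U\times\Delta^\bullet)\longrightarrow\cZ(U\times\Delta^\bullet)
$$
is a trivial Kan fibration of simplicial spaces. The case $m=0$ is (1). A trivial Kan fibration is an equivalence on realizations \cite[\S A.5]{SAG}. So $X_\infty\to\cZ$ is an $\aaa^1$-equivalence on affine schemes, which gives (2).
\end{proof}

The next lemma replaces Jouanolou's device when there are not enough line bundles.

\begin{lemma}\label{affine}
For $X\in\Sch$ there is an affine $W\in\Sch$ and a morphism $W\to X$, every base change of which is an equivalence on $\MO$.
\end{lemma}

\begin{proof}
Use induction on the number of affine open sets needed to cover $X$. Write $X=U\cup V$, with $U$ affine and $W_V\to V$ already constructed. The scheme $T=U\times_XW_V$ is affine. A closed embedding $T\to\aaa^j$ embeds $T$ as a closed subscheme of $U\times\aaa^j$ and of $W_V\times\aaa^j$. Glue these two schemes to $T\times\aaa^1$ along $T\times0$ and $T\times1$. The result $W$ is affine and of finite type, and it maps to $X$.

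By descent for closed coverings, $\MO(W)$ is the push-out of $\MO(U)\leftarrow\MO(T)\to\MO(W_V)$. By induction this is the push-out of $\MO(U)\leftarrow\MO(U\cap V)\to\MO(V)$, which is $\MO(X)$. The same argument applies after any base change.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
By Lemma \ref{cont}, we have to compare operations with transformations on $\Proj$. After shifting $A$, we may take $n=0$.

\emph{Reduction to $S=\Spec\zz$.} Write $X\in\Sch_S$ as a limit of schemes $X_\mu\in\Sch$ with affine transition maps. Then $A^0(X)=\colim A^0(X_\mu)$, and the $X_\mu$ are cofinal among the maps from $X$ to objects of $\Sch$. So the presheaf $A^0$ on $\Sch_S$ is the left Kan extension of the presheaf $A^0$ on $\Sch$ along $Y\mapsto Y\times S$. Hence operations $A^0\to B$ on $\Sch_S$ are the same as operations $A^0\to B(-\times S)$ on $\Sch$. The presheaf $B(-\times S)$ is a target theory over $\zz$.

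\emph{Reduction to free $A$ of finite rank.} For each $X$, the set $A^0(X)$ commutes with filtered colimits and reflexive coequalizers in $A$. Both sides of the claimed bijection turn such colimits into limits. Every module is obtained by such colimits from free modules of finite rank.

So assume $A=A(N)$, with $N$ as in Theorem \ref{TATE}. Then $A^0=\pi_0\cZ$, where $\cZ=\cZ(N)$. For $K\in\cD(\zz)$, let $\Phi(K)$ be the group of natural transformations $[-,K]\to\tilde B$ on compact objects. The functor $\Phi$ agrees with $\tilde B$ on compact objects, and takes filtered colimits to limits. Consider
$$
\Phi(\MO(\cZ))\xrightarrow{\ a\ }\Op(A^0,B)\xrightarrow{\ b\ }\lim_iB(X_i),
$$
where $a(\phi)(\alpha)=\phi(\MO(\alpha))$ and $b(G)=(G(\xi_i))_i$.

The composite is bijective by Proposition \ref{cells}(2). By Proposition \ref{cells}(1), $b(G)$ determines $G$ on affine schemes. By Lemma \ref{affine}, it then determines $G$ on all schemes. So $b$ is injective, and therefore $a$ is bijective.

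On the other hand, Theorem \ref{TATE} gives
$$
\Phi(\MO(\cZ))=\Phi(\cT(A))=\Hom_\laz(\cH(A),\mathsf B).
$$
By \eqref{corep}, this is the set of transformations on $\Proj$. By the construction of $\cT(A)\to\MO(\cZ)$, the transformation attached to $\phi$ is the restriction of $a(\phi)$. This proves the bijection.

Finally, $A^n\times A^n=(A\oplus A)^n$. If the family of $G$ is additive, then the operation $(\alpha,\beta)\mapsto G(\alpha+\beta)-G(\alpha)-G(\beta)$ vanishes on $\Proj$. So it is zero.
\end{proof}

\begin{remark}\label{converse}
Let $C^*$ be a presheaf of graded $\Omega^*$-modules on $\Sch$ whose graded pieces are target theories. Put $A=C^*(\Spec\zz)$, and assume that $A^*\to C^*$ is bijective on $\Proj$. If the conclusion of Theorem \ref{MAIN} holds for the sources $C^n$, then $C^*$ is free. Indeed, the inverse bijection extends to operations $C^n\to A^n$. Both composites are the identity by uniqueness.
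\end{remark}

\section{Applications}

\subsection{Operations on smooth schemes}

\begin{corollary}\label{smooth}
Let $S$ be any scheme. Let $\mathcal S\subset\Sch_S$ be a full subcategory containing the products of projective spaces, for example that of smooth quasi-projective $S$-schemes. Let $B^*$ be a presheaf of graded $\Omega^*$-modules on $\mathcal S$ such that $\Omega^*(P)\otimes_\laz B^*(S)\to B^*(P_S)$ is bijective for $P\in\Proj$. Then every family as in Theorem \ref{MAIN} with values in $B^m$ extends to an operation $A^n\to B^m$ on $\mathcal S$. If the family is additive, the extension can be chosen additive.
\end{corollary}

\begin{proof}
Regard the family as taking values in the free theory $\Omega^*\otimes_\laz B^*(S)$. Extend it by Theorem \ref{MAIN}, and compose with the action map $\Omega^*\otimes_\laz B^*(S)\to B^*$.
\end{proof}

Over a field of characteristic zero, $\Omega^*$ is the universal theory of Levine--Morel \cite{Le}. So every theory in the sense of \cite[Definition 2.1]{SU} satisfies the hypothesis, and we recover the existence statement of \cite[Theorem 5.1]{SU}.

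\subsection{Operations between free theories}

\begin{corollary}
Let $k$ be a field of characteristic zero. Every operation between free theories on smooth $k$-varieties is induced by a unique operation defined on all schemes. Identities between such operations, formed with sums, products and composition, hold on all schemes.
\end{corollary}

\begin{proof}
Free theories have the same values on $\Proj$ over $\zz$ and over $k$. So the given operation determines an operation on $\Sch$ by Theorem \ref{MAIN}, and one on all schemes by continuity. This restricts to the given one by the uniqueness theorem of \cite{PO}. Identities in $r$ variables are equalities of operations from a direct sum of $r$ free theories, so they can be checked on $\Proj$.
\end{proof}

This applies to Vishik's integral Adams operations and Symmetric operations.

\begin{proof}[Proof of Theorem \ref{MULT}]
The total group $A^*$ is the degree zero part of the free theory attached to the sum of all shifts of $A$. The total group $B^*$ is a target theory. So Theorem \ref{MAIN} applies to operations $G:A^*\to B^*$. By uniqueness in two variables, $G$ is a ring homomorphism if and only if it is one on $\Proj$.

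A natural ring homomorphism on $\Proj$ is determined by its value $\varphi:A\to B^*(S)$ on the point, and by the series $\gamma=G(z)$. Naturality for point embeddings says that $\gamma(0)=0$. Naturality for Segre embeddings says that $\varphi(F_A)(\gamma(x),\gamma(y))=\gamma(F_B(x,y))$. The remaining conditions hold automatically.
\end{proof}

\subsection{Generators of algebraic cobordism}

\begin{proof}[Proof of Theorem \ref{GEN}]
By continuity we may assume $X\in\Sch$. Let $n\le0$. The zero slice gives a natural map from $\Omega^n(X)$ to locally constant functions $X\to\laz^n$. Denote by $d(\alpha)$ the corresponding $\laz$-combination of idempotents. On $\Proj$, this is the constant term.

Let $\mu:A_0\to A_+\subset\laz\langle n\rangle$ and the section $\sigma$ be as in Proposition \ref{resol}. By Theorem \ref{MAIN}, the transformation $u\mapsto\sigma(u-d(u))$ extends to an operation $G:\Omega^n\to A_0^0$. The identity $\alpha=d(\alpha)+\mu G(\alpha)$ holds on $\Proj$, hence everywhere. The generators of $A_0$ have negative degrees. So $\mu G(\alpha)$ is an $\laz$-combination of classes of positive degree.
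\end{proof}

\section{Basic tools}\label{sec:tools}

This section does not depend on the results of Sections 3--6.

\subsection{Slices and connectivity}

\begin{theorem}[Bachmann--Hopkins \cite{BH}, with Spitzweck \cite{Sp1}]\label{HM}
Over $\zz$ and over any field, the quotient of $\MGL$ by polynomial generators of $\laz$ is $H\zz$. Consequently $s_q\MGL=\zz\{q\}\otimes\laz^{-q}$, and $f_q\MGL$ is a colimit of modules $\MGL\{j\}$ with $j\ge q$.
\end{theorem}

\begin{theorem}\label{BEM}
\begin{itemize}
\item[$(1)$] The sheaf $\un{\zz\{q\}}$ is zero for $q<0$. For $q=0$ and $q=1$ it is the cdh sheafification of $\zz$ and of $\mathbb G_m[1]$, respectively.
\item[$(2)$] The map $\lambda\,\zz\{q\}^{\sm}\to\un{\zz\{q\}}$ becomes an equivalence after $\LA$. On schemes over a field it is already an equivalence, both sides being extended by continuity.
\item[$(3)$] If $X$ has valuative dimension at most $d$, then $\un{\zz\{q\}}(X)$ is $(q-d)$-connective.
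\item[$(4)$] The Nisnevich sheaf $\zz\{q\}^{\sm}$ is $q$-connective.
\item[$(5)$] For $i:\Spec\ff_p\to\Spec\zz_{(p)}$ one has $i^!H\zz=H\zz\{-1\}$.
\end{itemize}
\end{theorem}

Parts (1)--(3) are in \cite[Theorem 1.1 and \S1.3]{BEM}. Parts (4) and (5) are in \cite{Ge} and \cite{Sp2}.

\begin{lemma}\label{conn}
Let $X\in\Sch$.
\begin{itemize}
\item[$(1)$] If $C$ is a $c$-connective cdh or Nisnevich sheaf of spectra, then $\LA C=|C(-\times\Delta^\bullet)|$ is a sheaf, and $\LA C(X)$ is $(c-\dim X)$-connective.
\item[$(2)$] If $N$ is very effective and $q\ge0$, then $\un{N\{q\}}(X)$ is $(q-\dim X)$-connective.
\item[$(3)$] Let $N\in\SH(\zz)$ have slices $\zz\{q\}\otimes G_q$, with $G_q$ free abelian. Suppose that the $(f_rN)\{-r\}$ are $c$-connective for some $c$ independent of $r$. Then $\pi_{2q,q}N=G_q$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Descent is an excision condition on squares, so it is preserved by colimits of presheaves of spectra. The cohomological dimension is bounded by the Krull dimension. Hence $C(X\times\Delta^j)$ is $(c-\dim X-j)$-connective. It enters the realization after $j$ suspensions.

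(2) We may assume $N=\Sigma^\infty Y_+$. Let $C_j$ be the suspension spectrum of $S^{q+j}\wedge\mathbb G_m^{\wedge(q+j)}\wedge Y_+$, a $(q+j)$-connective sheaf on smooth $X$-schemes. The spectrum in question is a colimit over $j$ of retracts of $\LA C_j(X\times(\pp^1)^j)$. Apply (1).

(3) The groups $H^{2j,j}(\Spec\zz)$ and $H^{2j+1,j}(\Spec\zz)$ vanish for $j\ge1$, by Theorem \ref{BEM}(3) and $\operatorname{Pic}\zz=0$. By (2), the slice tower converges. So $\pi_{2q,q}N=\pi_{2q,q}f_qN=\pi_{2q,q}s_qN$.
\end{proof}

\begin{theorem}[Goodwillie, Arone; see \cite{AK}]\label{tower}
For a $1$-connective spectrum $C$ there is a natural tower $P_d(C)$ under $\Sigma^\infty\Omega^\infty C$, with layers $(C^{\wedge d})_{h\Sigma_d}$. The fibre of $\Sigma^\infty\Omega^\infty C\to P_d(C)$ is $d$-connective.
\end{theorem}

We apply this to a $1$-connective sheaf $C$ by taking $\tau_{\ge1}$ of its sections and then sheafifying the tower.

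\subsection{Eilenberg--Mac Lane spaces}

Let $k$ be a prime field. The motive $M$ extends to Nisnevich sheaves of spectra on smooth $k$-schemes. It preserves colimits, tensor products and connectivity. For connective $C$ we have
\begin{equation}\label{stab}
M(C)=\colim_j\tilde M(\Omega^\infty C[j])[-j].
\end{equation}

Call a motive \emph{cellular} if it lies in the localizing subcategory generated by the $\zz\{m\}$, $m\ge0$. For $k=\ff_p$, let $\cC_p$ be the class generated under colimits by the $\zz_{(p)}\{m\}$, $m\ge0$. The mapping spectra between these generators are connective. So $\cC_p$ is closed under extensions, and it is generated under sifted colimits by sums of the generators. It is also closed under tensor products. For $K\in\cC_p$, the motive $f_mK$ is $m$-connective, since $f_m$ preserves colimits.

\begin{proposition}\label{EM}
Let $q\ge1$.
\begin{itemize}
\item[$(1)$] The counit $M(\zz\{q\}^{\sm})\otimes\qq\to\qq\{q\}$ is an equivalence.
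\item[$(2)$] The motive $M(\zz\{q\}^{\sm})$ is cellular.
\item[$(3)$] If $k=\ff_p$, then $M(\zz\{q\}^{\sm})_{(p)}\in\cC_p$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) Let $\tilde K$ be the sheaf of $K$-theory spectra of rank zero. Then $\tilde K\otimes\qq=\bigoplus_{q\ge1}\qq\{q\}^{\sm}$, and $\Omega^\infty\tilde K$ is motivically equivalent to $BGL$ \cite{MV}. The map $\Sigma^\infty\pp^\infty\to\tilde K$ induces an equivalence on rational motives of infinite loop spaces, because the homology of $BGL$ is the symmetric algebra on the reduced homology of $\pp^\infty$.

By iterated bar constructions and \eqref{stab}, $\tilde M(\pp^\infty)\otimes\qq=M(\tilde K)\otimes\qq$. Under this identification the counit is the Chern character $(z^q/q!)_q$, which is an equivalence.

(3) We use normed monoids in motivic spaces, as in \cite[\S1.4]{BH}. Let $T$ be the free normed monoid on a pointed space. It is a normed functor, so $D_q^\otimes T=TD_q^\wedge$ for the extended powers. Put $K_q=K(\zz_{(p)}(q),2q)$. The main theorem of \cite{BH} states that $K_q=D_q^\otimes K_1$ for $q\ge1$. Extended powers and the forgetful functor preserve sifted colimits. The monadic resolution of $K_1$ therefore gives
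$$
K_q=|\,TD_q^\wedge T^\bullet K_1\,|.
$$
On reduced motives, $D_q^\wedge$ acts as the motivic extended power $D_q$, and $T$ acts as $\bigoplus_{j\ge1}D_j$.

We claim that each $D_j$ preserves $\cC_p$. It preserves sifted colimits, and $\bigoplus_{j\ge0}D_j$ takes sums to tensor products. So it suffices to consider $\zz_{(p)}\{m\}$. By the Thom isomorphism, $D_j(\zz_{(p)}\{m\})=M(B_{et}\Sigma_j)_{(p)}\{jm\}$. The \'etale classifying space of a $p$-group is $\aaa^1$-contractible in characteristic $p$ \cite[\S4.3]{MV}. By transfer from a Sylow subgroup, $M(B_{et}\Sigma_j)_{(p)}=\zz_{(p)}$. This proves the claim.

Since $M(K_1)_{(p)}=M(\pp^\infty)_{(p)}$, we get $\tilde M(K_q)_{(p)}\in\cC_p$. Now resolve $\zz_{(p)}\{q\}^{\sm}$ by the sheaves $\Sigma^\infty(\Omega^\infty\Sigma^\infty)^\bullet K_q$. For connected $Y$, the reduced motive of $\Omega^\infty\Sigma^\infty Y$ is $\bigoplus_{d\ge1}(\tilde M(Y)^{\otimes d})_{h\Sigma_d}$. So all the terms have their $p$-local motives in $\cC_p$.

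(2) It is enough to check cellularity rationally and modulo each prime $\ell$. By (1) and (3), we may assume that $\ell$ is invertible in $k$. Then, for $a\ge2q$, the mod $\ell$ motive of $K(\zz/\ell(q),a)$ is a sum of shifts of effective Tate motives. This is proved in \cite[\S3]{Vo} in characteristic zero, and in \cite[\S3]{HKO} in general; the comparison of motives with $H\ff_\ell$-modules is in \cite[\S5]{HKO}. By \eqref{stab}, $M(\zz/\ell\{q\}^{\sm})/\ell$ is cellular. It contains $M(\zz\{q\}^{\sm})/\ell$ as a summand.
\end{proof}

\subsection{Hilbert schemes}

The following is a variant of the model of \cite{BEH} for $n=0$.

\begin{proposition}\label{hilb}
Let $k$ be a prime field, $n\ge1$, and let $Z_k$ be the infinite loop space of $\MGL\{n\}$ over $k$. Every map from a compact object to $M(Z_k)$ factors through $M(\alpha):M(X)\to M(Z_k)$, for some smooth quasi-projective $X$ and some $\alpha\in\Omega^n(X)$.
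\end{proposition}

\begin{proof}
Let $Y=\coprod_dY_d$ be the stack of finite syntomic schemes with a map to $\pp^n$, graded by degree. It is a commutative monoid under disjoint union. By \cite[\S1.3]{EHK}, applied to the tangential structure $K_{\mathrm{rk}=0}\times\pp^n\to K$, its group completion $Y^{\mathrm{gp}}$ is motivically equivalent to $\Omega^\infty(\MGL\wedge\pp^n_+)$. The space $Z_k$ is a retract of the latter. So it suffices to prove the statement for $Y^{\mathrm{gp}}$.

Let $H_{j,d}$ parametrize local complete intersections $V\subset\aaa^j$ of length $d$, together with a map $V\to\pp^n$. It is smooth and quasi-projective. By \cite[Lemma 3.5.1]{EHK}, $\colim_jH_{j,d}\to Y_d$ is a motivic equivalence.

Consider the open subset of $H_{j,d}$ where the first coordinate embeds $V$ in $\aaa^1$, and the map lands in $\aaa^n$. It is an affine space. It is dense, since finite local complete intersections are smoothable. By purity and stratification of the complement, $\tilde M(H_{j,d})$ is $1$-connective. Hence so is $\tilde M(Y_d)$.

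Let $t$ be the class of a point of $Y_1$. By the last paragraph, the class in $M(Y)$ of any section of $Y_d$ is locally equal to $t^d$. So all sections of $Y$ become invertible in $M(Y)[t^{-1}]$. The algebra $M(Y^{\mathrm{gp}})$ is initial among commutative $M(Y)$-algebras with this property. Therefore $M(Y^{\mathrm{gp}})=M(Y)[t^{-1}]$. This is the colimit of copies of $M(Y)$, mapping to $M(Y^{\mathrm{gp}})$ by translates of $Y\to Y^{\mathrm{gp}}$. A map from a compact object factors through one copy, and then through a finite union of the $H_{j,d}$.
\end{proof}

\end{document}
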